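# Bayesian Mechanism Design without Independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a black-box reduction from mechanism design to algorithm design for bidders with arbitrarily correlated types. In any downward-closed setting, it turns an allocation algorithm into a mechanism that is exactly Bayesian incentive compatible, is ex post individually rational, never pays a bidder, and loses at most $\varepsilon$ in expected welfare. Given an oracle for the prior, the running time is polynomial in $1/\varepsilon$, the number of bidders, and the number of types per bidder. Earlier reductions of this kind require independent types.

Under the same constraints on payments, we give an approximation scheme for revenue. We also answer a question of Fu, Liaw, Lu and Tang: selling only to the highest bidder can lose an unbounded factor in revenue. For values in $[1,H]$, the worst-case factor is $\Theta(\log\log H)$.

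## 1 Introduction

When bidders' types are independent, incentives add little to the difficulty of maximizing expected welfare. Hartline and Lucier [HL10] showed that any algorithm for single-parameter bidders can be converted into a Bayesian incentive compatible (BIC) mechanism with almost the same welfare. Hartline, Kleinberg and Malekian [HKM11] and Bei and Huang [BH11] extended this to general valuations. Dughmi, Hartline, Kleinberg and Niazadeh [DHKN21] removed the incentive error caused by sampling.

These reductions replace each report by a surrogate with the same marginal distribution. Under independence the other bidders cannot notice, so incentives can be repaired one bidder at a time. Under correlation, repairing one bidder changes the problem faced by the others. Two types of the same bidder also disagree about what a given report will bring.

Crémer and McLean [CM88] exploit such disagreement through side bets, but their bets can charge a bidder far more than her value. Fu, Liaw, Lu and Tang [FLLT18] studied correlated auctions under two constraints that exclude such bets: no bidder pays more than her value for what she receives, and the seller never pays a bidder. We adopt both constraints and ask: *does Bayesian mechanism design still reduce to algorithm design when types are correlated?* We show that it does.

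**The Model.** There are $n$ bidders, each with at most $m$ types. The joint prior is arbitrary and may have $m^n$ profiles in its support. We access it by asking for the probability that each bidder's type lies in a specified set. Such queries can be answered efficiently for mixtures of product distributions, hidden Markov models, and graphical models of bounded treewidth. The feasibility constraint is downward closed and otherwise unknown.

**Main result.** For values in $[0,1]$, Theorem 1 converts any algorithm into an exactly BIC mechanism that obeys both payment constraints and loses at most $\varepsilon$ in welfare. After polynomial preprocessing, each run calls the algorithm at most once. For example, take subadditive bidders who answer demand queries. Feige's algorithm [Fei09] then yields a BIC auction with half the optimal welfare, less $\varepsilon$, under any correlation.

To our knowledge, no such reduction was known for correlated types even with approximate incentives. The dependence on the size of the type space cannot be avoided [GLT19]. Black-box reductions that preserve worst-case guarantees are impossible for dominant strategies [CIL12]. Unlike [DHKN21], we treat only finite type spaces.

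**Connection to revenue and lookahead auctions.** Ronen's lookahead auction [Ron01] sells only to the highest bidder and earns half the optimal dominant-strategy revenue. The constant was improved in [DFK11, CHLW11] by considering more bidders. Against the BIC optimum, Fu et al. proved a 5-approximation under a regularity assumption. They asked whether some BIC auction that sells only to the highest bidder always earns a constant fraction of the optimum. Theorem 3 shows that the answer is no and determines the order of the loss.

Efficient approximation is nevertheless possible. Theorem 2 gives a multiplicative approximation scheme without regularity, also for many items. Cai, Daskalakis and Weinberg [CDW12] reduced revenue to virtual welfare and extended their characterization to correlated bidders. An exactly BIC reduction for independent bidders appears in [COVZ21].

The closest result to Theorem 2 is by Bhalgat, Gollapudi and Munagala [BGM13, Theorem B.1]. For correlated multi-unit auctions they obtain additive error and approximate incentives, in time polynomial in a bound on likelihood ratios. We use their multiplicative-weights approach. We need no such bound, and we obtain exact incentives when types are inverse-polynomially separated.

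**Our techniques.** Suppose each bidder were paid the welfare of the others. A profitable misreport would then be an improvement to the algorithm, and local search would remove it. This idea is close to that of Nisan and Ronen [NR07]. It requires large subsidies, however. The usual remedy, the Clarke pivot, relies on optimality at every profile, which a black box does not provide.

We look instead for an offsetting charge that need only work in expectation under each type's beliefs. Our key lemma turns a dual certificate against such a charge into a rerouting of one bidder's input that raises welfare. Carrying out the rerouting requires only the prior and the dual variables. Hence polynomially many reroutings can be composed without multiplying the calls to the algorithm. The lemma charges a bidder according to the sign of a net dual flow, as in the Lagrangian analysis of [FLLT18], which builds on [CDW16].

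For exact incentives, we pool similar types and add a convex reward for pooling to the local-search potential. At a local optimum, imitating a similar type either changes nothing or loses more than the sampling error. A related effect separates clusters in Hartigan's method for $k$-means [TV10]. Dissimilar types are handled by the familiar device of mixing in a strictly truthful mechanism, as in [NST12].

## 2 Preliminaries

**Settings and Mechanisms.** An outcome is a tuple $o=(o_1,\dots,o_n)$. Feasibility is *downward closed*: replacing any $o_i$ by $\emptyset$ preserves it. Bidder $i$ has a listed set $T_i$ of at most $m$ types. A type $w$ values $o_i$ at $w(o_i)\ge0$, with $w(\emptyset)=0$. The profile $t$ is drawn from a prior $f$ with positive marginals $f_i(w)$. We write $\mathrm{Wel}(A)$ for the expected welfare of a possibly randomized algorithm $A$, and $[y]_+=\max(y,0)$.

A mechanism maps each profile of reports to a random feasible outcome and payments $p_i$. Utilities are quasilinear. The *regret* $\mathrm{Reg}_i(w,v)$ is the expected gain of type $w$ from reporting $v$, when the other reports are drawn from $f(\cdot\mid t_i=w)$. A mechanism is *BIC* if all regrets are at most $0$, and *$\varepsilon$-BIC* if they are at most $\varepsilon$.

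A mechanism is *ex post individually rational* (IR) if $\mathbf E[p_i]\le\mathbf E[t_i(o_i)]$ at every profile. It has *no negative payments* if $\mathbf E[p_i]\ge0$ at every profile. The mechanisms in Theorems 1 and 2 satisfy both conditions for every realization of their coins.

**Access to the Prior.** A *box oracle* returns $\Pr[t\in S_1\times\dots\times S_n]$ for given sets $S_i\subseteq T_i$. A *point oracle* provides only $f(t)$, the marginals, and samples conditioned on one bidder's type. A box oracle simulates a point oracle by sampling one coordinate at a time. Oracle calls, calls to $A$, value queries, arithmetic operations and biased coin flips each count as one step.

**Tests.** Let $0$ denote an extra type with the zero valuation. For each bidder $i$ and each pair $\{v,w\}\subseteq T_i\cup\{0\}$, fix an outcome $o_{vw}$ that can be given to $i$ alone. Let $d(v,w)=|v(o_{vw})-w(o_{vw})|$.

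The *test* $\{v,w\}$ offers $o_{vw}$ to $i$ at price $(v(o_{vw})+w(o_{vw}))/2$ and sells if her reported value exceeds the price. There are at most $nm^2$ tests. To *mix in tests at rate $\nu$* is to run each test with probability $2\nu$, run the given mechanism with probability $1-2\nu nm^2$, and otherwise do nothing.

Every test is truthful, and type $w$ loses $d(v,w)/2$ in test $\{v,w\}$ by reporting $v$. This gives the following.

**Fact 1.** *After mixing in tests at rate $\nu$, the regret of $w$ for $v$ is at most $[\mathrm{Reg}_i(w,v)]_+-\nu\, d(v,w)$.*

**Multiplicative Weights.** We use the standard guarantee; see [AHK12].

**Fact 2.** *There is an efficient procedure with $J=O(b^2\eta^{-2}\log 2K)$ rounds and the following property. In round $k$ it picks a distribution $\lambda^k$ on $[K]$ and then receives a vector $r^k\in[-b,b]^K$, which may depend on $\lambda^k$. At the end,*
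$$\max_c\frac1J\sum_k r^k_c\le\frac1J\sum_k\langle\lambda^k,r^k\rangle+\eta .$$

## 3 Welfare with Correlated Bidders

**Theorem 1.** *Let values lie in $[0,1]$, let the prior be given by a box oracle, and let $A$ be any allocation algorithm. For $\varepsilon,\zeta\in(0,1)$, randomized preprocessing in time $\mathrm{poly}(n,m,1/\varepsilon,\log(1/\zeta))$ produces a mechanism with these properties.*

1. *It runs in polynomial time, calls $A$ at most once, and always charges $0\le p_i\le t_i(o_i)$.*
2. *It is exactly BIC with probability at least $1-\zeta$ over the preprocessing.*
3. *Its welfare, in expectation over all randomness, is at least $\mathrm{Wel}(A)-\varepsilon$.*

*Suppose also that every two types of a bidder differ by at least $\Delta$ on some known feasible outcome. Then, counting the preprocessing among the mechanism's private coins, the mechanism is BIC with no failure probability, in time $\mathrm{poly}(n,m,1/\varepsilon,\log(1/\Delta))$.*

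Most of the work is in the next proposition, which allows small subsidies and small regret between dissimilar types. We prove it in Section 3.1 and remove both defects in Section 3.2.

**Proposition 1.** *In the setting of Theorem 1, partition each $T_i$ into groups. Suppose two types in a group differ by at most $\beta\le1/(2n)$ on every outcome that $A$ can return. For $\delta\in(0,1)$, in time $\mathrm{poly}(n,m,1/\delta,\log(1/\zeta))$ one can compute a polynomial-time mechanism that calls $A$ at most once and always satisfies*
$$-(2n\beta+\delta)\le p_i\le t_i(o_i).$$
*With probability at least $1-\zeta$, its welfare is at least $\mathrm{Wel}(A)-4n\delta$, all its regrets are at most $\delta$, and its regrets within a group are at most $0$.*

### 3.1 Proof of Proposition 1: Local Search with Pooling and Rerouting

Set
$$\theta=\frac{\delta}{n^2m},\qquad \tau=\frac{\delta\theta^2}{16nm},\qquad \eta=\frac{\delta\tau^2}{72},\qquad \rho=\frac\eta n .$$

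**Reweighting rare types.** An unlikely type barely affects welfare, but its incentives must still be right. Call $w\in T_i$ *rare* if $f_i(w)<\theta$, and *common* otherwise. Give it weight $\omega_w=\tau/2$ if it is rare and $\omega_w=f_i(w)/2$ if it is common. Define
$$g(t)=\begin{cases} f(t)/2&\text{if no type in $t$ is rare},\\ \omega_{t_i}f(t_{-i}\mid t_i)&\text{if $t_i$ is the only rare type in $t$},\\ 0&\text{otherwise.}\end{cases}$$

The total mass of $g$ is at most $1$, and profiles with a rare type have mass at most $nm\tau/2$. Each weight is at least $\tau/2$, and each bidder's weights sum to at most $1$. Moreover,
$$g(w,t_{-i})=\omega_w f(t_{-i}\mid w)\quad\text{whenever $t_{-i}$ has no rare type.}\tag{1}$$

The measure $g$ is a sum of at most $nm+1$ scaled restrictions of $f$ to boxes. We can therefore compute its box probabilities and sample from it, returning a null sample with the missing probability.

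**The potential.** A *state* consists of a partition of each $T_i$ into *cells*, each contained in a group, and a randomized algorithm $B$ that maps profiles of cells to outcomes. Initially the cells are singletons and $B=A$. Write $[w]$ for the cell of $w$, write $[t]$ for the profile of cells, and let $\omega(C)=\sum_{w\in C}\omega_w$. Define
$$W=\sum_t g(t)\,\mathbf E\sum_j t_j\big(B_j([t])\big),\qquad \Phi=W+\frac\delta2\sum_i\ \sum_{\text{cells $C$ of }i}\omega(C)^2 .$$
Then $0\le\Phi\le2n$.

Fix a bidder $i$, and let $s$ range over profiles of the other bidders' cells. We write $g(w,s)$, $g(C,s)$ and $g(s)$ for the masses of the corresponding boxes. Call $(C,s)$ *plausible* if $g(C,s)>\rho\, g(s)$, and let $\chi(C,s)$ be the indicator of this. For every cell $C$,
$$\sum_s g(C,s)\big(1-\chi(C,s)\big)\le\rho.\tag{2}$$

**Imitation moves.** Take $w\in T_i$ and a cell $C\ne[w]$. The *imitation move* $(w,C)$ removes $w$ from its cell. It adds $w$ to $C$ if they lie in the same group, and otherwise makes $\{w\}$ a cell.

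On the cell now containing $w$, the new algorithm runs $B(C,s)$ if $(C,s)$ is plausible, and $B([w],s)$ if not. Here $C$, $[w]$ and plausibility refer to the old state. All other cells, including what remains of $[w]$, are treated as before.

With $s=[t_{-i}]$, the change in welfare on profiles with $t_i=w$ is
$$G(w,C)=\sum_{t:\,t_i=w}g(t)\chi(C,s)\,\mathbf E\sum_j\Big(t_j(B_j(C,s))-t_j(B_j([w],s))\Big).$$

If $w$ joins $C$, profiles with $t_i\in C$ lose at most $n\rho=\eta$ by (2). The second term of $\Phi$ changes by $\delta\omega_w(\omega(C)-\omega([w])+\omega_w)$. If $w$ becomes a singleton, no other profile is affected, and that term changes by $\delta\omega_w(\omega_w-\omega([w]))$.

Hence, if the move raises $\Phi$ by at most $2\eta$, then
$$G(w,C)+\delta\omega_w\big(\omega(C)-\omega([w])\big)\le3\eta-\delta\omega_w^2+\begin{cases}0&\text{if $w$ and $C$ share a group},\\ \delta\omega_w&\text{otherwise.}\end{cases}\tag{3}$$
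The term $-\delta\omega_w^2$ will absorb all errors.

**Rerouting moves.** Payments will be computed from stand-in valuations. A *proxy* $a$ for bidder $i$ assigns valuations $a_1,\dots,a_n$ to each cell profile $(C,s)$, subject to
$$a_i\in\operatorname{conv}(C\cup\{0\}),\qquad a_j\in\operatorname{conv}(s_j)\quad(j\ne i).$$
Define
$$Q_a(C,s)=\mathbf E\sum_j a_j(B_j(C,s)),\qquad D_a(w,C)=\sum_s g(w,s)\chi(C,s)\big(Q_a([w],s)-Q_a(C,s)\big).$$

The bidder will in effect receive the others' welfare and be charged $Q_a$. Thus $D_a(w,C)$ measures the charge that $w$ saves by imitating $C$. Proxies form a convex set, $D_a$ is linear in $a$, and $|D_a|\le n$.

**Lemma 1.** *For every distribution $\lambda$ on pairs $(w,C)$, there are a proxy $a^\lambda$ and a rerouting move that leaves the cells unchanged and changes $\Phi$ by at least $\rho\langle\lambda,D_{a^\lambda}\rangle$. The new algorithm makes polynomially many box queries and one call to $B$. The proxy can be evaluated with polynomially many box queries.*

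*Proof.* Define the net flow into cell $C$ at $s$ by
$$z_s(C)=\sum_{w,C'}\lambda(w,C')\,g(w,s)\,\chi(C',s)\big(\mathbf 1[C=C']-\mathbf 1[C=[w]]\big).$$
Then $\sum_Cz_s(C)=0$, and every proxy satisfies
$$\langle\lambda,D_a\rangle=-\sum_{s,C}z_s(C)\,Q_a(C,s).\tag{4}$$
If $z_s(C)>0$, then $(C,s)$ is plausible, so $\rho z_s(C)\le\rho g(s)<g(C,s)$.

The new algorithm acts as follows on an input $(C,s)$ with $z_s(C)>0$. With probability $\rho z_s(C)/g(C,s)$, it replaces $C$ by a cell $C'$ drawn in proportion to $[-z_s(C')]_+$. It then runs $B$. Other inputs go to $B$ unchanged.

Let $\bar t_j^{\,C,s}$ be bidder $j$'s mean valuation under $g$ conditioned on $[t]=(C,s)$. Let $\hat t_j^{\,s}$ be the average of these means over $C$, weighted by $[z_s(C)]_+$. This is $j$'s mean valuation among the profiles rerouted at $s$. It does not depend on their destination.

Define $a^\lambda$ at $(C,s)$ as follows.

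- If $z_s(C)>0$, set $a_j=\bar t_j^{\,C,s}$ for all $j$.
- If $z_s(C)<0$, set $a_i=0$ and $a_j=\hat t_j^{\,s}$ for $j\ne i$.
- If $z_s(C)=0$, use any fixed type from each cell.

This is a proxy, and the means are computable by box queries.

A cell with $z_s(C)>0$ gives up mass $\rho z_s(C)$, whose welfare per unit was exactly $Q_{a^\lambda}(C,s)$. A cell with $z_s(C)<0$ receives mass $-\rho z_s(C)$. The new welfare per unit of that mass is at least $Q_{a^\lambda}(C,s)$, because bidder $i$'s value is nonnegative. Summing and applying (4) proves the lemma. ∎

**The search.** Repeat the following, restarting after each move.

1. Estimate the change in $\Phi$ under every imitation move to within $\eta/2$. If some estimate exceeds $3\eta/2$, make that move.
2. For each bidder, run the procedure of Fact 2 on the pairs $(w,C)$. When it picks $\lambda$, give it an estimate $\widehat D$ of $D_{a^\lambda}$ with error at most $\eta$ in each coordinate. If $\langle\lambda,\widehat D\rangle>2\eta$, make the rerouting move for $\lambda$.
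3. If no move was made, stop. For each bidder, let $a$ be the average of her proxies from Step 2.

Suppose all estimates are accurate. Each move then raises $\Phi$ by at least $\rho\eta$, so there are at most $2n/(\rho\eta)$ moves. If this count is exceeded, we output the mechanism that does nothing.

Each move adds one input transformation in front of $B$. Thus $B$ always runs in polynomial time and calls $A$ once. Every estimated quantity is the mean of a samplable variable of magnitude $O(n)$. By Hoeffding's inequality and a union bound, all estimates are accurate with probability $1-\zeta$ within the claimed time. Assume from now on that they are.

At termination, (3) holds for all $w$ and $C\ne[w]$. Fact 2 and linearity give
$$D_a(w,C)\le4\eta\qquad\text{for all }w,C.\tag{5}$$

**The mechanism.** On reports $t$, draw $o\sim B([t])$. Bidder $i$ is *served* if $[t]$ is plausible for her and no other bidder reports a rare type. If served, she receives $o_i$ and pays
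$$a_i(o_i)+\sum_{j\ne i}\big(a_j(o_j)-t_j(o_j)\big)-n\beta,$$
where $a$ is her proxy at $[t]$. Otherwise she receives $\emptyset$ and pays nothing. In either case she also gets a rebate of $\delta\,\omega([t_i])$.

We have $0\le a_i(o_i)\le t_i(o_i)+\beta$, and $|a_j(o_j)-t_j(o_j)|\le\beta$ for $j\neq i$. These give the stated bounds on $p_i$, whether or not the estimates were accurate.

**Incentives.** A bidder's own report affects her only through its cell. So consider a type $w$ reporting some $v\in C\ne[w]$. If she is served, her utility before the rebate is
$$u(C,t)=\mathbf E\sum_jt_j(B_j(C,s))-Q_a(C,s)+n\beta,$$
where $t_i=w$ and $s=[t_{-i}]$. We have $u(C,t)\in[-1,2]$ and $u([w],t)\in[0,2]$. Therefore
$$\chi(C,s)u(C,t)-\chi([w],s)u([w],t)\le\chi(C,s)\big(u(C,t)-u([w],t)\big)+2\big(1-\chi([w],s)\big).$$
Summed over $t_{-i}$ with weights $g(w,t_{-i})$, the left side is at most $G(w,C)+D_a(w,C)+2\rho$, by (2).

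Now delete from this sum the terms in which $t_{-i}$ contains a rare type. If $w$ is rare, these terms have no mass. If $w$ is common, deleting them changes the sum by at most
$$\tfrac32nm\tau\le\delta\theta^2/8\le\delta\omega_w^2/2.$$
By (1), what remains is $\omega_w$ times the true regret before rebates. Hence
$$\omega_w\mathrm{Reg}_i(w,v)\le G(w,C)+D_a(w,C)+2\rho+\tfrac12\delta\omega_w^2+\delta\omega_w\big(\omega(C)-\omega([w])\big).$$

Apply (3) and (5), and note that $3\eta+4\eta+2\rho\le9\eta=\delta\tau^2/8\le\delta\omega_w^2/2$. The regret is at most $0$ within a group and at most $\delta$ otherwise.

**Welfare.** Under $f$, a rare type occurs with probability at most $nm\theta$. So initially $2W\ge\mathrm{Wel}(A)-\delta$. Since $\Phi$ increases, $W$ falls by at most $n\delta/2$ in total.

Withholding outcomes at implausible profiles costs at most $nm\rho$ under $g$. Discarding profiles with a rare type costs at most $n^2m\tau/2$. On the remaining profiles $f=2g$, so the welfare is at least
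$$\mathrm{Wel}(A)-\delta-n\delta-2nm\rho-n^2m\tau\ge\mathrm{Wel}(A)-4n\delta.$$
This proves Proposition 1. ∎

**Remark 1.** With singleton groups, $\beta=0$ and all cells stay singletons, so a point oracle suffices. Dropping the rebates then gives $0\le p_i\le t_i(o_i)$ and regret at most $2\delta$. Thus the reduction works with a point oracle if $\varepsilon$-BIC is enough.

### 3.2 Proof of Theorem 1: Exact Incentives without Subsidies

Assume without loss of generality that $\zeta\le\varepsilon/(8n)$. Set
$$\nu=\frac{\varepsilon}{16n^2m^2},\qquad b=\frac{\varepsilon}{4nm},\qquad d_0=\frac{\nu b}{8nm},\qquad \delta=\frac{\nu d_0}2 .$$

**Finding tests.** Run $A$ on $N=\lceil4nm^2/\varepsilon\rceil$ independent samples from $f$. Let $S_i$ be the set of outcomes it gives bidder $i$. For $v,w\in T_i\cup\{0\}$, choose $o_{vw}\in S_i$ to maximize $|v(o)-w(o)|$. The resulting $d$ is a pseudometric.

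Modify $A$ so that it replaces $o_i$ by $\emptyset$ whenever $|v(o_i)-w(o_i)|>d(v,w)$ for some pair. By exchangeability, a fresh sample beats all $N$ earlier ones for a fixed pair with probability at most $1/(N+1)$. The expected welfare loss is therefore at most $\varepsilon/4$.

Let the groups be the connected components of the graph on $T_i$ that joins $v$ and $w$ when $d(v,w)<d_0$. They meet the hypothesis of Proposition 1 with $\beta=md_0$.

**Reserves.** Among the $m+1$ intervals $(kb,(k+1)b)$ with $0\le k\le m$, one contains none of the numbers $d(w,0)$ for $w\in T_i$. Let $c_i$ be its left endpoint. Call $w$ *active* if $d(w,0)\ge c_i+b$, and *inactive* otherwise.

Apply Proposition 1 to the valuations $\tilde w=[w-c_i]_+$. This clipping does not increase distances and costs at most $nmb=\varepsilon/4$ in welfare. Inactive types have $\tilde w=0$ on every outcome of the modified $A$. Subsidies are at most $2n\beta+\delta\le\nu b/2$.

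The *main phase* runs the resulting mechanism with two changes.

- A bidder with an inactive report receives nothing and makes no transfer.
- A bidder with an active report makes the prescribed transfer. She receives $o_i$, for an extra charge $c_i$, exactly when her reported value for it exceeds $c_i$.

Under an active report, the second step gives type $w$ a surplus of at most $\tilde w(o_i)$, with equality if she is truthful. In particular, the main phase is ex post IR for every realization. Finally, mix in the tests, using the original valuations, at rate $\nu$.

**Incentives.** In the main phase, the regret of $w$ for $v$ is at most $\nu d(v,w)/2$. There are four cases.

- If $v$ is inactive, the report yields utility $0$, so the regret is at most $0$.
- If $v$ is active and $w$ is inactive, the gain is at most the subsidy $\nu b/2$, and $d(v,w)\ge b$.
- If both are active and lie in different groups, the regret is at most $\delta=\nu d_0/2$, and $d(v,w)\ge d_0$.
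- If both are active and lie in the same group, the regret is at most $0$.

By Fact 1, the final regret is at most $-\nu d(v,w)/2\le0$.

**Removing subsidies.** Let $p_i$ be the total charge in the main phase, and charge $[p_i]_+$ instead. To compensate, suppose bidder $i$ reports an active type $v$ and her test $\{v,0\}$ is drawn. She then buys at a price of at least $b/2$. Simulate the main phase and reduce this price by
$$\frac{1-2\nu nm^2}{2\nu}\,[-p_i]_+\le\frac b4 .$$
Expected payments are unchanged at every profile of reports. Every realized payment now lies in $[0,t_i(o_i)]$.

**Welfare.** Beyond the two losses of $\varepsilon/4$, we lose $4n\delta$ in Proposition 1, $2\nu n^2m^2$ to the tests, and $n\zeta$ to failure. Each of these is at most $\varepsilon/8$.

For the last statement of the theorem, add the known distinguishing outcomes to $S_i$, so that $d(v,w)\ge\Delta$ for distinct types. Every misreport then has regret at most $-\nu\Delta/2$ when preprocessing succeeds, and at most $1$ when it fails. Taking $\zeta\le\nu\Delta/4$ makes the overall regret nonpositive. ∎

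## 4 Revenue with Correlated Bidders

Values now need not be bounded. Let $\mathrm{OPT}$ be the optimal revenue of a BIC, ex post IR mechanism with no negative payments.

For each type $w$, assume we know a feasible outcome attaining her largest value $V_w$. Let $V_{vw}=\max(V_v,V_w)$. Types are *$\Delta$-separated* if we know tests with $d(v,w)\ge\Delta V_{vw}$ for every two types of a bidder.

A *virtual valuation* for $i$ is a real linear combination of the valuations in $T_i$. An *$\alpha$-approximation for virtual welfare* takes one virtual valuation per bidder and returns a feasible outcome with at least $\alpha$ times the maximum total.

**Theorem 2.** *Suppose we have a point oracle and an $\alpha$-approximation for virtual welfare. There is a mechanism running in time $\mathrm{poly}(n,m,1/\varepsilon)$ that always charges $0\le p_i\le t_i(o_i)$, earns at least $(\alpha-\varepsilon)\mathrm{OPT}$, and has $\mathrm{Reg}_i(w,v)\le\varepsilon V_{vw}$. If types are $\Delta$-separated, it can be made exactly BIC in time $\mathrm{poly}(n,m,1/\varepsilon,1/\Delta)$.*

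We have $\alpha=1$ for a single item, for additive bidders, and for matching markets. For a single item with values in $\{1,\dots,m\}$ we can take $\Delta=1/m$, so the exactly BIC scheme is fully polynomial.

*Proof.* Let $R=\sum_{i,w}f_i(w)V_w$, which we may assume is positive. Every ex post IR mechanism earns at most $R$. Offering type $w$'s best outcome to bidder $i$ at price $V_w$ earns at least $f_i(w)V_w$. Hence $R\le nm\,\mathrm{OPT}$.

For each $c=(i,w,v)$ with $V_{vw}>0$, including $v=w$, let $r_c=\mathrm{Reg}_i(w,v)/V_{vw}$. Under the payment constraints $r_c\in[-2,1]$, and all other regrets vanish. For a distribution $\lambda$ on these triples, define
$$L(M,\lambda)=\frac{\mathrm{Rev}(M)}R-\frac2\varepsilon\langle\lambda,r(M)\rangle,\qquad \mu_i(w,v)=\frac{2\lambda_{i,w,v}}{\varepsilon f_i(w)V_{vw}},$$
with $\mu_i(w,v)=0$ if $V_{vw}=0$.

Collecting terms by reported profile gives $L=\sum_t\mathbf E\sum_i\big(\phi_{i,t}(o_i)+k_{i,t}\,p_i\big)$, where
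$$\phi_{i,t}=\sum_v\mu_i(t_i,v)f(t)\,t_i-\sum_w\mu_i(w,t_i)f(w,t_{-i})\,w,$$
$$k_{i,t}=\frac{f(t)}R-\sum_v\mu_i(t_i,v)f(t)+\sum_w\mu_i(w,t_i)f(w,t_{-i}).$$

Under the payment constraints, the term for $t$ is at most the maximum welfare for the virtual valuations $\phi_{i,t}+[k_{i,t}]_+t_i$. Let $M_\lambda$ run the $\alpha$-approximation on these valuations. It charges $t_i(o_i)$ if $k_{i,t}>0$, and $0$ otherwise. Every BIC mechanism has $r\le0$, so
$$L(M_\lambda,\lambda)\ge\alpha\,\mathrm{OPT}/R.\tag{6}$$

Run the procedure of Fact 2 with $\eta=\varepsilon^2/(24nm)$. Use conditional samples to estimate $r(M_\lambda)$ to within $\eta$, with total failure probability at most $\varepsilon/4$. Let $\bar M$ be the uniform mixture of the mechanisms obtained. If the estimates are accurate, (6) gives
$$0\le\max_c r_c(\bar M)\le\frac\varepsilon2\cdot\frac{\mathrm{Rev}(\bar M)-\alpha\,\mathrm{OPT}}R+3\eta,$$
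where the first inequality comes from a triple with $v=w$.

Thus $r_c(\bar M)\le5\varepsilon/8$ and $\mathrm{Rev}(\bar M)\ge(\alpha-\varepsilon/4)\mathrm{OPT}$. Count the sampling among the mechanism's coins. Failure adds at most $\varepsilon/4$ to each $r_c$ and costs at most $\varepsilon\,\mathrm{OPT}/4$ in the revenue bound. This proves the first claim.

For exact incentives, let $\nu=\varepsilon/(4nm^2)$. Apply the first claim with accuracy $\nu\Delta$ and mix in tests at rate $\nu$. The result is BIC by Fact 1. It earns at least $(1-\varepsilon/2)(\alpha-\nu\Delta)\mathrm{OPT}\ge(\alpha-\varepsilon)\mathrm{OPT}$. ∎

## 5 Bayesian Lookahead Auctions

We now sell one item and identify types with values. A *Bayesian lookahead auction* is a BIC, ex post IR auction that allocates only to a highest bidder at every profile.

**Theorem 3.** *For values in $[1,H]$, some Bayesian lookahead auction with no negative payments earns $\Omega(\mathrm{OPT}/\log\log H)$. There are priors on which every Bayesian lookahead auction, even one with negative payments, earns $O(\mathrm{OPT}/\log\log H)$.*

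The second statement answers the question of Fu et al. whether or not negative payments are allowed. We prove it here. The first statement is proved in Appendix A.

In the example below, a losing bidder who overbids is made to buy the item at her bid. A lookahead auction cannot make this threat. The threat is never carried out in equilibrium, so one item can discipline many bidders at once.

**Example 1.** Fix integers $K\ge12$ and $M\ge0$. Let $N=2^K$ and $n=K^2+MK4^N$. The bidders are $0,1,\dots,n$. For $j\in[N]$, $k\in[K]$ and $s\in\{\pm1\}^N$, define
$$v_{jk}=4^j(1+k/K),\quad \mu_{jk}=2^k4^{-j},\quad c_j=K4^{-j},\quad D_{jk}(s)=2^{-N}(1+2^{-k}s_j).$$

A *state* is either a string $s$ or a pair $(j,k)$. Bidder $0$'s value reveals the state. In state $s$ it is a tiny number specific to $s$, and in state $(j,k)$ it is $v_{jk}+2\cdot4^j$.

Every other bidder has the *main* values $v_{jk}$, a tiny *idle* value, and one tiny *decoy* value per state. We give the prior, and measure revenue, in unnormalized weights.

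- In state $s$, one bidder $i\ge1$ is selected and the rest of $1,\dots,n$ are idle. For each $i$, she has value $v_{jk}$ with weight $\mu_{jk}D_{jk}(s)$, and the decoy value of $s$ with weight $M$.
- State $(j,k)$ has weight $c_j+M$. Bidders $1,\dots,n$ independently have value $v_{jk}$ with probability $c_j/(c_j+M)$, and the state's decoy value otherwise.

Tiny values are distinct numbers in $[z/2,z]$, where $z\le2^{-K}$ and $z$ times the total weight is at most $1$. If $M=0$, the decoys are omitted.

**Claim 1.** $\mathrm{OPT}\ge nNK/4$.

*Proof.* Read the state from bidder $0$'s bid, and sell only in two situations.

- In state $s$, suppose exactly one bidder $i\ge1$ bids a main value, say $v_{jk}$. If $s_j=1$, sell to her at price $q_{jk}=2^{-k}4^j/2$.
- In state $(j,k)$, suppose exactly one bidder $i\geq1$ bids in $(v_{jk},2\cdot4^j]$. Sell to her at her bid.

Prices lie between $0$ and the bid. Bidder $0$ never wins, and all prices exceed $z$, so only main types could gain by lying.

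Consider type $v_{jk}$. Conditioned on a string state, her truthful utility is $(1+2^{-k})(v_{jk}-q_{jk})/2>v_{jk}/2$. A tiny report wins nothing. A report $v_{j'k'}$ with $j'\ne j$ wins with probability $1/2$ in string states and never in state $(j,k)$. A report $v_{jk'}$ with $k'<k$ only raises her price. A report $v_{jk'}$ with $k'>k$ saves at most $\mu_{jk}q_{jk}=1/2$ in weighted utility, and loses at least $c_j4^j/K=1$ in state $(j,k)$.

So the auction is BIC. Each of the $nNK$ main types contributes at least $\mu_{jk}q_{jk}/2=1/4$. ∎

The next lemma, proved in Appendix A, bounds revenue when the threat is absent. We write $\mathbf E_{jk}$ for expectation over $s\sim D_{jk}$.

**Lemma 2.** *Consider options $(x_{jk},p_{jk})$ with $0\le x_{jk}(s)\le1$ and $0\le p_{jk}(s)\le v_{jk}x_{jk}(s)$. Suppose a buyer with value $v_{jk}$ and belief $D_{jk}$ gains at most $\xi\ge0$ by switching from option $(j,k)$ to $(j,k+1)$ or to any $(j-1,k')$. Then*
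$$\sum_{j,k}\mu_{jk}\mathbf E_{jk}[p_{jk}]\le204N+96N^2\xi.$$

**Claim 2.** *If $M=96KN^2$, every Bayesian lookahead auction earns at most $209nN$. If $M=0$, the same holds for those with no negative payments.*

*Proof.* Fix $i\ge1$. Given the state, the other bids have the same distribution whichever non-idle type she has. Each report therefore has a well-defined expected allocation and payment in each state. Let $\sigma_i\ge0$ be the largest subsidy over main reports and states.

In state $(j,k)$, the truthful main report and the deviations in Lemma 2 are all below bidder $0$'s bid. They win nothing, so by ex post IR their payments lie in $[-\sigma_i,0]$.

In the string states, replace payments by their positive parts. The resulting options satisfy Lemma 2 with $\xi=K\sigma_i$, since $\sigma_i(1+c_j/\mu_{jk})\le K\sigma_i$. So bidder $i$'s main types pay at most $204N+96KN^2\sigma_i$.

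If $M>0$, the decoy of the state with the largest subsidy knows the state and can secure utility $\sigma_i$. Bidders with tiny values receive total weighted value at most $1$. They therefore pay at most $1-M\sum_i\sigma_i$ altogether.

In the pair states, bidder $0$ pays at most $\sum_{j,k}(c_j+M)4^{j+1}\le4nN$. The terms in $\sigma_i$ cancel or vanish, and the total is at most $208nN+1$. ∎

Take $M=96KN^2$. By the two claims, the ratio of the revenues is at least $K/836$. We can choose $z=2^{-O(N)}$, so after rescaling the values lie in $[1,H]$ with $\log_2\log_2H\le K+O(1)$. This proves the second statement of Theorem 3. The case $M=0$ also gives a gap of $\Omega(\sqrt n)$ against lookahead auctions with no negative payments.

## 6 Conclusions and Discussion

Black-box welfare reductions do not need independence. Under arbitrary correlation, exact incentives, ex post individual rationality and nonnegative payments can be obtained together. Revenue can also be approximated efficiently, although restricting sales to the highest bidder loses an unbounded factor.

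Our reductions use probability queries as well as samples. We do not know whether samples alone suffice for welfare under both payment constraints.

Exact incentives cost time polynomial in $\log(1/\Delta)$ in Theorem 1, but polynomial in $1/\Delta$ in Theorem 2. The pooling argument does not directly close this gap, because its moves raise welfare and need not preserve revenue. Can near-optimal revenue be achieved with exact incentives in time polynomial in $\log(1/\Delta)$?

## Appendix A: Proofs from Section 5

*Proof of Lemma 2.* Let $b_{jk}=p_{jk}/v_{jk}$ and $a_{jk}=x_{jk}-b_{jk}$. Both take values in $[0,1]$. Let $B_{jk}$ and $A_{jk}$ be their means under uniform $s$, and let $u_{jk}=\mathbf E_{jk}[a_{jk}]$. Dividing each assumed constraint by $v_{jk}\ge1$ gives
$$u_{jk}\ge\mathbf E_{jk}[a_{j'k'}]+(1-v_{j'k'}/v_{jk})\,\mathbf E_{jk}[b_{j'k'}]-\xi.$$

Every $D_{jk}$ is between $1/2$ and $3/2$ times the uniform distribution $U$. Also $D_{jk}=2D_{j,k+1}-U$ and $v_{j,k+1}/v_{jk}\le13/12$. The deviation from $(j,k)$ to $(j,k+1)$ therefore gives
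$$u_{jk}\ge2u_{j,k+1}-A_{j,k+1}-B_{j,k+1}/8-\xi.$$

For $j<N$, put $h_j=u_{j+1,K}+2^{-K}+2\xi$. Since $v_{j,k+1}\le v_{j+1,K}/2$, the deviation from $(j+1,K)$ to $(j,k+1)$ gives
$$A_{j,k+1}+B_{j,k+1}/4\le h_j-\xi.$$
Together these imply
$$B_{j,k+1}/8\le2(h_j-u_{j,k+1})-(h_j-u_{jk}).$$

Multiply by $2^k$ and sum over $k<K$. Since $h_j-u_{j1}\ge-1$,
$$\frac1{16}\sum_{k\ge2}2^kB_{jk}\le N(u_{j+1,K}-u_{jK})+3+2N\xi.$$
Summed over $j<N$, the right side is at most $4N+2N^2\xi$.

The omitted terms $2^kB_{jk}$, those with $k=1$ or $j=N$, total at most $4N$. Hence $\sum_{j,k}2^kB_{jk}\le68N+32N^2\xi$. Finally, $\mu_{jk}\mathbf E_{jk}[p_{jk}]\le3\cdot2^kB_{jk}$. ∎

*Proof of the first statement of Theorem 3.* Let $\mathrm{LA}$ be the best revenue of a Bayesian lookahead auction with no negative payments, and let $L=\lfloor\log_2H\rfloor+1$. The second-price auction shows that the expected second-highest value is at most $\mathrm{LA}$. Adding the best reserve among $1,2,\dots,2^{L-1}$ shows that the expected highest value is at most $2L\cdot\mathrm{LA}$.

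Take an optimal auction and fix a bidder. Let $x_v$ and $p_v$ be her allocation and payment for report $v$, as functions of the other bids. Let $r$ be the highest other bid. Let $\chi_v$ indicate that $v$ is highest, with a fixed tie-breaking order. Write $\mathbf E_v$ for expectation given her value $v$, and set
$$y_v=\chi_v\Big(x_v-\frac{p_v}{2v}\Big),\qquad Y_v=\mathbf E_v[y_v],\qquad P_v=\mathbf E_v[\chi_vp_v],$$
$$\ell_v=\mathbf E_v[(1-\chi_v)vx_v],\qquad r_v=\mathbf E_v[\chi_vr],\qquad Z_v=P_v/2-\ell_v-4r_v.$$
Then $0\le y_v\le\chi_v$ and $Z_v\le P_v/2\le vY_v$.

Let $\sum^*$ sum over bidders and their values, weighted by marginal probability. We have $\sum^*\ell_v\le\mathrm{LA}$, $\sum^*r_v\le\mathrm{LA}$ and $\sum^*vY_v\le2L\cdot\mathrm{LA}$. Hence
$$\mathrm{OPT}\le{\textstyle\sum^*}(P_v+\ell_v)\le2{\textstyle\sum^*}Z_v+11\,\mathrm{LA}.\tag{7}$$
For $w\le v/2$ we have $vy_w\le vx_w-p_w$ pointwise. Incentive compatibility then gives
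$$v\,\mathbf E_v[y_w]\le\mathbf E_v[vx_v-p_v]\le vY_v-Z_v-4r_v.\tag{8}$$

For $0<\gamma\le1/2$, offer each bidder a menu. Option $w$ offers the item with probability $y_w$ at price $\max(r,\gamma w/2)$, and she may decline. On report $v$, the auction selects the option that type $v$ prefers. It completes the sale only if $\chi_v=1$ and the price is at most $v$. A truthful report obtains the best utility available from the menu, so this is a Bayesian lookahead auction.

Consider a type with $\gamma vY_v<Z_v\le2\gamma vY_v$. Option $v$ gives her at least $(1-\gamma/2)vY_v-r_v$. By (8), this beats every option $w\le v/2$. It is also at least $vY_v/2$, because $Z_v>0$ implies $r_v\le vY_v/4$.

She therefore buys with probability at least $Y_v/2$, at a price of at least $\gamma v/4$, and pays at least $Z_v/16$. Such types contribute at most $16\,\mathrm{LA}$ to $\sum^*Z_v$.

Apply this for $\gamma=2^{-1},\dots,2^{-J}$, where $J=\lceil\log_22L\rceil$. The remaining types have $Z_v\le vY_v/(2L)$ and contribute at most $\mathrm{LA}$. By (7), $\mathrm{OPT}\le(32J+13)\,\mathrm{LA}$. ∎
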